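\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Torsion in infinite class field towers]{Torsion in infinite class field towers and embedding problems with finite kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

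\begin{abstract}
We show that the Galois group of an infinite $p$-class field tower can have torsion, and hence infinite cohomological dimension. For every prime $p$ we construct number fields whose $p$-class tower group is infinite and generated by elements of order $p$, and others where it is infinite and has any prescribed finite $p$-group as a direct factor. To obtain these examples, we extend Ozaki's realization theorem from finite towers to infinite ones. For $p=2$ and $p=3$ we deduce that the class of $p$-class tower groups of number fields is closed under extensions with finite kernel.
\end{abstract}
\maketitle

\section{Introduction}
Can an infinite $p$-class field tower have a non-trivial automorphism of finite order over its base? Fix a prime $p$. For a number field $K$, let $\wt K$ be the maximal pro-$p$ extension of $K$ unramified at all places, the archimedean ones included, and put $G_K=\Gal(\wt K/K)$. It has been known since Golod and Shafarevich \cite{GS} that $G_K$ can be infinite, but their argument does not identify the group. A pro-$p$ group of finite cohomological dimension is torsion-free, so our question is tied to that of whether an infinite $G_K$ must have finite cohomological dimension. In this paper we show, for every $p$, that torsion does occur and that the dimension can be infinite.

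For a pro-$p$ group $G$ we write $H^i(G)=H^i(G,\Fp)$, and we let $d(G)$ and $r(G)$ be the dimensions of $H^1(G)$ and $H^2(G)$. The rank of the unit group of $K$ is denoted by $u(K)$. Our results concern the following class of extensions.

\begin{definition}\label{def:tower}
A Galois pro-$p$ extension $L$ of a number field $K$ is a \emph{tame tower} if $L=\wt{K_1}$ for some finite Galois $p$-extension $K_1/K$ which is unramified above $p$ and $\infty$. Let $\Gamma=\Gal(L/K)$ and let $t$ be the number of primes of $K$ that ramify in $L$. We say that $L/K$ \emph{has enough units} if
$$u(K)\geq r(\Gamma)+2d(\Gamma)+t.$$
\end{definition}

\noindent We now outline the construction. The inertia groups of a ramified tame tower are finite subgroups of $\Gamma$. By Abhyankar's lemma, a suitable base change $K'/K$ makes the tower unramified, so that $\Gamma$ becomes a quotient of $G_{K'}$. But torsion need not lift from a quotient, and we therefore have to determine the infinite group $G_{K'}$ exactly. Since $H^2(\Gamma)$ is finite, any excess of $G_{K'}$ over $\Gamma$ is already visible as a central extension of one finite layer of $L/K$, and this layer can be fixed before $K'$ is chosen. If there are enough units, a Chebotarev condition then rules out all such extensions. A second ramified prime allows us to solve, in addition, a prescribed central embedding problem. Finally, we need an infinite tower with enough units. We obtain one from a base change of degree prime to $p$ which adds units and leaves $\Gamma$ unchanged.

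Our first result answers the question above.

\begin{theorem}\label{thm:torsion}
For every prime $p$ there is an infinite pro-$p$ group $\Gamma$, topologically generated by finitely many elements of order $p$, with the following property. Every pro-$p$ group which maps onto $\Gamma$ with finite kernel is isomorphic to $G_K$ for infinitely many totally real number fields $K$.
\end{theorem}

Applying this to $\Gamma$ and to $A\times\Gamma$ gives the next statement.

\begin{corollary}\label{cor:torsion}
Let $p$ be any prime.
\begin{enumerate}
\item There are number fields $K$ such that $G_K$ is infinite and has no non-trivial torsion-free quotient. Thus $G_K$ and all of its non-trivial quotients have infinite cohomological dimension.
\item Every finite $p$-group $A$ is a direct factor of an infinite group $G_K$.
\end{enumerate}
\end{corollary}

Theorem \ref{thm:torsion} is deduced from a general realization theorem.

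\begin{theorem}\label{thm:main}
Let $L/k$ be a tame tower with enough units and with Galois group $\Gamma$. Let $\pi:E\to\Gamma$ be a surjection of pro-$p$ groups with finite kernel. Then there are infinitely many finite extensions $K/k$, in which all real places split, such that $L\subset\wt K$ and such that some isomorphism $G_K\cong E$ identifies the restriction map $G_K\to\Gamma$ with $\pi$.
\end{theorem}

For the two smallest primes, unramified towers need no hypothesis on units.

\begin{theorem}\label{thm:closed}
Let $p=2$ or $p=3$, and let $k$ be any number field. Every pro-$p$ group which maps onto $G_k$ with finite kernel is isomorphic to $G_K$ for infinitely many finite extensions $K/k$.
\end{theorem}

\begin{remark}
We do not prove Theorem \ref{thm:closed} for $p\geq5$, where the result on relative class numbers that we use is not available to us. Nor do we decide whether $G_K$ always has a torsion-free open subgroup.
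\end{remark}

Earlier work on cohomological dimension has mostly gone in the opposite direction. Labute \cite{Labute} found tamely ramified maximal pro-$p$ extensions whose Galois groups have dimension $2$. The unramified case remained open much longer; see the introduction of \cite{Vogel}. Maire \cite{Maire} used cup products to exclude certain quotients of dimension $2$ when $p=2$. Recently Vogel \cite{Vogel} proved that $G_K$ has dimension $2$ for many imaginary quadratic fields and $p=3,5,7$. We know of no earlier example of an infinite $G_K$ shown to have torsion or infinite dimension.

The closest earlier work is Ozaki's theorem \cite{Ozaki} that every \emph{finite} $p$-group is some $G_K$, together with its proof by Hajir, Maire and Ramakrishna \cite{HMR}; see also \cite{Kim, MS}. In \cite{Ozaki, HMR} infinite groups are realized only over fields of infinite degree. From \cite{HMR} we take the choice of Frobenius elements in a free summand of the Galois group of the governing field, the use of two linked primes, and the preliminary base change when $\mu_p\subset K$. Our Lemma \ref{lem:norms} is a variant of their lower bound for the number of Minkowski units \cite[Theorem 2.9]{HMRdef}. Those arguments take place in the top field of a finite tower, whose class number is prime to $p$. What we add is a substitute for this top field, the treatment of ramified towers, and infinite towers to which the method applies.

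\subsection{Organization}
Section \ref{sec:deep} contains the group theory which reduces the determination of an infinite tower to a finite layer. In Section \ref{sec:torsion} we state two propositions on base change and deduce the three theorems from them. Section \ref{sec:data} collects what we need from class field theory, and the two propositions are proved in Section \ref{sec:basechange}.

\section{Central extensions and deep quotients of pro-$p$ groups}\label{sec:deep}
A pro-$p$ group $Q$ is finitely presented exactly when $d(Q)$ and $r(Q)$ are finite. By the Hochschild--Serre spectral sequence, this property is preserved by group extensions. Throughout the paper, $C$ is a cyclic group of order $p$.

\begin{definition}
A finite quotient $\Delta$ of $Q$ is \emph{deep} if the inflation map $H^i(\Delta)\to H^i(Q)$ is surjective for $i=1,2$.
\end{definition}

\begin{lemma}\label{lem:deep}
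If $Q$ is finitely presented, then $Q/U$ is deep for every sufficiently small open normal subgroup $U$. If $\Delta$ is a deep quotient of $Q$, then $\Delta\times C$ is a deep quotient of $Q\times C$.
\end{lemma}
\begin{proof}
The first claim holds because $H^i(Q)=\varinjlim H^i(Q/U)$ is finite for $i\leq 2$. The second follows from the K\"unneth formula, by which $H^2(Q\times C)$ is spanned by $H^2(Q)$, $H^2(C)$ and the cup products $H^1(Q)\cup H^1(C)$.
\end{proof}

\begin{lemma}\label{lem:detect}
Let $F\subset L\subsetneq L'$ be Galois pro-$p$ extensions of a field $K$, and suppose that $\Gal(F/K)$ is a deep quotient of $\Gal(L/K)$. Then $L'$ contains an extension $M$ of $F$ of degree $p$ which is Galois over $K$ and is not contained in $L$.
\end{lemma}
\begin{proof}
Put $G=\Gal(L'/K)$ and $H=\Gal(L'/L)$. Since $G$ is pro-$p$ and $H\neq1$, we have $H\neq H^p[H,G]$. So $G$ has a quotient $\hat Q$ which is a central extension of $\Gal(L/K)$ by $\Fp$. Its class is inflated from that of a central extension $R$ of $\Gal(F/K)$ by $\Fp$. Hence there is a homomorphism $\hat Q\to R$, compatible with the maps to $\Gal(F/K)$, which is the identity on $\Fp$. The composite $G\to R$ is surjective and is non-trivial on $H$. We take $M$ to be the fixed field of its kernel.
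\end{proof}

\section{Infinite class tower groups with torsion}\label{sec:torsion}
We use two classical inequalities. Let $S$ be a finite, possibly empty, set of finite primes of $K$ not above $p$, and let $G_S$ be the Galois group of the maximal pro-$p$ extension of $K$ unramified outside $S$. Then $d(G_S)$ is finite and, by Shafarevich \cite[Chapter 11]{Koch},
\begin{equation}\label{eq:shaf}
r(G_S)\leq d(G_S)+u(K)+1.
\end{equation}
In particular, the Galois group of a tame tower is finitely presented. Secondly, a non-trivial finite $p$-group $G$ satisfies the Golod--Shafarevich inequality $r(G)>d(G)^2/4$ \cite[Chapter 7]{Koch}.

Call $K'/K$ \emph{admissible} if it is a non-empty succession of cyclic extensions of degree $p$, each unramified above $p$ and $\infty$. In that case all real places split, and
\begin{equation}\label{eq:units}
u(K')+1=[K':K]\,(u(K)+1).
\end{equation}
The proofs of the following two propositions are given in Section \ref{sec:basechange}.

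\begin{prop}\label{prop:ram}
Let $L/K$ be a tame tower with enough units. There is an admissible extension $K'/K$ with $K'\cap L=K$ such that $LK'/K'$ is a tame tower with enough units and the following holds. If a prime of $K$ has ramification index $e$ in $L$, then the primes of $K'$ above it have ramification index $\max(1,e/p)$ in $LK'$.
\end{prop}

\begin{prop}\label{prop:ext}
Let $K$ be a number field with $u(K)\geq r(G_K)+3d(G_K)$, and let $E\to G_K$ be a central extension by $\Fp$. There is an admissible extension $K'/K$ and an isomorphism $G_{K'}\cong E$ compatible with the maps to $G_K$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
As $E$ is pro-$p$ and $\ker\pi$ is finite, $\pi$ factors as
$$E=E_m\to E_{m-1}\to\dots\to E_0=\Gamma,$$
where each map is a central extension by $\Fp$. All the $E_i$ are finitely presented. Applying Proposition \ref{prop:ram} repeatedly, we reach a field $K_0$ for which $LK_0/K_0$ is an unramified tame tower with group $\Gamma$. This means that $LK_0=\wt{K_0}$ and $G_{K_0}\cong\Gamma$. By \eqref{eq:units}, further applications allow us to assume that $u(K_0)\geq r(E_i)+3d(E_i)$ for all $i$. Now $m$ applications of Proposition \ref{prop:ext} give a field $K$ as required. The tower $\wt K/K$ has enough units, so Proposition \ref{prop:ram} produces such fields of arbitrarily large degree.
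\end{proof}

\subsection{An infinite tower with enough units}
Theorem \ref{thm:torsion} follows at once from Theorem \ref{thm:main} and the next proposition.

\begin{prop}\label{prop:seed}
For every $p$ there is a totally real field $k$ and an infinite tame tower $L/k$ with enough units whose Galois group is generated by finitely many inertia groups of order $p$.
\end{prop}
\begin{proof}
Let $D=\QQ(\sqrt2)$ if $p$ is odd, and let $D=\QQ(\cos(2\pi/7))$ if $p=2$. Then $D$ is totally real, has class number one, and is cyclic over $\QQ$ of prime degree $\ell\neq p$. Choose $t\geq3$ with $(t-1)^2\geq4(t-1+p)$, and then $n$ with $p^n\geq5t+1$. By Dirichlet's theorem there is a prime $q_0\equiv1\pmod{2p^n}$ which is inert in $D$. Likewise there are distinct primes $q_1,\dots,q_t\equiv1\pmod{2p}$ which are inert in $D$ and are primitive roots modulo $q_0$.

Let $B$ be the subfield of $\QQ(\mu_{q_0})$ of degree $p^n$, and let $k_0$ be a cyclic field of degree $p$ and conductor $q_1\cdots q_t$. Both are totally real. Put
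$$k=BD,\qquad k_1=kk_0,\qquad L=\wt{k_1},\qquad \Gamma=\Gal(L/k).$$
The primes $q_1,\dots,q_t$ remain prime in $k$. So $L/k$ is a tame tower with exactly $t$ ramified primes, each of ramification index $p$.

We first show that $L$ is infinite. The compositum of the degree $p$ subfields of the $\QQ(\mu_{q_i})$, $1\leq i\leq t$, is unramified over $k_0$. Hence $d=d(G_{k_0})\geq t-1$. By \eqref{eq:shaf} we have $r(G_{k_0})\leq d+p\leq d^2/4$, so $\wt{k_0}$ is infinite. It is contained in $L$.

Next we find generators. The $p$-extension $k/D$ is ramified at a single place, so the class number of $k$ is prime to $p$ \cite[Theorem 10.4]{Washington}. The Frattini quotient of $\Gamma$ is therefore generated by inertia. Thus $\Gamma$ is generated by $t$ inertia groups of order $p$, and $d(\Gamma)\leq t$.

To bound the relations, we descend $L/k$ to $B$. The field $L$ is Galois over $\QQ$. By the Schur--Zassenhaus theorem, $\Gal(L/\QQ)=P\rtimes\langle\tau\rangle$, where $P=\Gal(L/D)$ is pro-$p$ and $\tau$ has order $\ell$. As $D$ has class number one, the Frattini quotient of $P$ is generated by the images of inertia groups at $q_0,\dots,q_t$. A Frobenius element at $q_i$ generates $\Gal(D/\QQ)$ and acts on the tame inertia group as the $q_i$-th power. Since $q_i\equiv 1\pmod p$, it follows that $\tau$ acts trivially on the Frattini quotient of $P$. By Burnside's theorem on automorphisms of order prime to $p$, it acts trivially on $P$. Hence its fixed field $L_0$ is the maximal pro-$p$ subextension of $L/\QQ$, we have $L=L_0D$, and $\Gamma\cong\Gal(L_0/B)$.

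The ramification indices of $L_0/Bk_0$ are powers of $p$ dividing $\ell$, so they are trivial. Conversely, $\wt{Bk_0}$ is a pro-$p$ extension of $\QQ$ inside $L$. Thus $L_0=\wt{Bk_0}$. Let $S$ consist of the $t$ primes of $B$ above $q_1,\dots,q_t$. By Abhyankar's lemma, $L_0$ is the maximal pro-$p$ extension of $B$ which is unramified outside $S$ and has ramification indices at most $p$. So $\Gamma$ is obtained from the group $G_S$ of $B$ by killing the $p$-th powers of $t$ elements. In particular $d(G_S)=d(\Gamma)\leq t$, and \eqref{eq:shaf} gives $r(\Gamma)\leq r(G_S)+t\leq p^n+2t$. We conclude that
\[
u(k)=\ell p^n-1\geq p^n+5t\geq r(\Gamma)+2d(\Gamma)+t.\qedhere
\]
\end{proof}

\subsection{The primes $2$ and $3$}
For a finite extension $k'/k$, let $\Cl(k'/k)$ be the kernel of the norm map $\Cl(k')\to\Cl(k)$.

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Let $k$ have signature $(r_1,r_2)$, and order the extensions $k'/k$ in which all real places split by the norm of their relative discriminant. By Bhargava, Shankar and Wang \cite[Theorem 6]{BSW}, the average order of $\Cl(k'/k)[3]$ over the quadratic ones is $1+3^{-r_1-r_2}$ (see also \cite{DW}), and the average order of $\Cl(k'/k)[2]$ over the non-Galois cubic ones is $1+2^{-2r_1-2r_2}$. Both averages are less than $2$. So $k$ has a proper extension $k'$ for which $[k':k]$ and $|\Cl(k'/k)|$ are prime to $p$. By Lemma \ref{lem:coprime} below, $G_{k'}\cong G_k$. Iterating, we may make $u(k')$ as large as we like. Then $\wt{k'}/k'$ has enough units, and Theorem \ref{thm:main} applies.
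\end{proof}

\begin{remark}
Take $p=3$ and let $k$ be one of the fields of \cite[Theorem D]{Vogel}, so that $G_k$ is infinite of cohomological dimension $2$. Theorem \ref{thm:closed}, applied to $A\times G_k$, gives $3$-class tower groups of virtual cohomological dimension $2$ whose torsion elements form any prescribed finite $3$-group $A$.
\end{remark}

\section{Ramification data and unramified embedding problems}\label{sec:data}
The material of this section is essentially classical (compare \cite[Chapter 11]{Koch}). We include proofs in order to have it in the exact form we need. By a \emph{character of $K$} we mean an element of $H^1(K,\Fp)$. Put
$$V_K=\{a\in K^*: v(a)\equiv0\ (\mathrm{mod}\ p)\text{ for all finite }v\}/K^{*p}.$$
This is a finite $\Fp$-vector space which contains the units modulo $p$-th powers, so $\dim V_K\geq u(K)$. We denote its dual by $V_K^\vee$. Let $U_v$ be the unit group of $K_v$, with $U_v=K_v^*$ for archimedean $v$. The image of $V_K$ in $K_v^*/K_v^{*p}$ lies in $U_v/U_v^p$.

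\begin{definition}
A \emph{ramification datum} of $K$ is a family $\eps=(\eps_v)$ of continuous homomorphisms $U_v\to\Fp$, almost all zero. Its \emph{class} $[\eps]\in V_K^\vee$ is the map $a\mapsto\sum_v\eps_v(a)$.
\end{definition}

Through the local reciprocity maps, each character $\chi$ of $K$ has a datum, which is non-zero exactly at the places where $\chi$ ramifies. If $K'/K$ is finite, composition with the local norms turns a datum $\eps$ of $K$ into a datum $\eps\circ N$ of $K'$, of class $[\eps]\circ N_{K'/K}$. If $\eps$ is the datum of $\chi$, then $\eps\circ N$ is the datum of $\chi|_{K'}$.

\begin{lemma}\label{lem:cft}
A datum $\eps$ is the datum of a character if and only if $[\eps]=0$.
\end{lemma}
\begin{proof}
Let $\mathcal C_K$ be the id\`ele class group. The characters of $K$ are the continuous characters of the compact group $\mathcal C_K/\mathcal C_K^p$. The kernel of $\prod_vU_v/U_v^p\to\mathcal C_K/\mathcal C_K^p$ is the image of $V_K$. The lemma follows by Pontryagin duality.
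\end{proof}

Let $\alpha\in H^2(G_K)$ classify the central extension $1\to\Fp\to E\to G_K\to1$. A \emph{solution} is a continuous homomorphism $\rho:\Gal(\overline K/K)\to E$ lifting the projection to $G_K$. Each decomposition group maps to $G_K$ through a quotient of $\hat\ZZ$, and does so trivially at the archimedean places. Hence $\alpha$ vanishes in every $H^2(K_v,\Fp)$. The map $H^2(K,\Fp)\to\prod_vH^2(K_v,\Fp)$ is injective, as one sees by restricting to $K(\mu_p)$ and using the Hasse principle for the Brauer group. So solutions exist.

The image of a decomposition group under a solution $\rho$ is a central extension of a procyclic group, hence is abelian, and inertia maps into $\Fp$. Thus $\rho$ has a ramification datum, just as a character does. The other solutions are the twists of $\rho$ by characters. By Lemma \ref{lem:cft}, the class of the datum of $\rho$ depends only on $\alpha$. We denote it by
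$$o_K(\alpha)\in V_K^\vee.$$

\begin{lemma}\label{lem:obs}
Let $\alpha\in H^2(G_K)$.
\begin{enumerate}
\item Every datum of class $o_K(\alpha)$ is the datum of a solution.
\item We have $o_K(\alpha)=0$ if and only if $\alpha=0$.
\item If $K'/K$ is finite and $f:G_{K'}\to G_K$ is the restriction map, then $o_{K'}(f^*\alpha)=o_K(\alpha)\circ N_{K'/K}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), twist any solution by a character given by Lemma \ref{lem:cft}. By (1), $o_K(\alpha)$ vanishes if and only if there is an unramified solution. Since $E$ is pro-$p$, such a solution is the same thing as a section of $E\to G_K$. This proves (2). For (3), restrict a solution to $K'$; its datum $\eps$ becomes $\eps\circ N$.
\end{proof}

\begin{lemma}\label{lem:coprime}
If $[k':k]$ and $|\Cl(k'/k)|$ are prime to $p$, then $f:G_{k'}\to G_k$ is an isomorphism.
\end{lemma}
\begin{proof}
As the degree is prime to $p$, the norm is surjective on the $p$-parts of the class groups, and $N_{k'/k}:V_{k'}\to V_k$ is surjective. The first of these maps is also injective, by hypothesis. So $f^*$ is bijective on $H^1$, and by Lemma \ref{lem:obs}(2) and (3) it is injective on $H^2$. Thus $f$ is surjective, and the five-term exact sequence gives $H^1(\ker f)^{G_k}=0$. Hence $\ker f=1$.
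\end{proof}

\begin{lemma}\label{lem:cheb}
Let $F$ be a number field and $z\in V_F^\vee$. There are infinitely many primes $\fQ\nmid p$ of $F$, unramified and of degree one over $\QQ$, which carry a non-zero datum supported at $\fQ$ of class $z$. If $F'/F$ is cyclic of degree $p$ and ramified at some finite prime not above $p$, then we may also require $\fQ$ to be inert in $F'$.
\end{lemma}
\begin{proof}
Let $H=F(\mu_p,\sqrt[p]{V_F})$ and fix a generator $\zeta$ of $\mu_p$. The space $V_F$ injects into $F(\mu_p)^*/F(\mu_p)^{*p}$. By Kummer theory there is therefore a $\sigma\in\Gal(H/F(\mu_p))$ with $\sigma(\sqrt[p]a)=\zeta^{z(a)}\sqrt[p]a$ for all $a\in V_F$. Since $H/F$ is unramified outside $p\infty$, we have $H\cap F'=F$. So if $F'$ is given, we can extend $\sigma$ to $HF'$ so that it is non-trivial on $F'$. By Chebotarev's theorem, infinitely many primes $\fQ\nmid p$, unramified and of degree one over $\QQ$, lie below a prime $\mathfrak P$ with Frobenius $\sigma$. The residue field of such a $\fQ$ has order $q\equiv1\pmod p$. The congruence $x^{(q-1)/p}\equiv\zeta^{\eps(x)}\pmod{\mathfrak P}$, for $x\in U_\fQ$, defines the required datum $\eps$.
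\end{proof}

\section{Base change in a tame tower}\label{sec:basechange}
In this section $L/K$ is a tame tower with Galois group $\Gamma$, and $K_1$ is as in Definition \ref{def:tower}. We let $T$ be the set of ramified primes, and put $t=|T|$, $d=d(\Gamma)$ and $r=r(\Gamma)$. By a \emph{layer} we mean a finite Galois extension $F/K$ with $K_1\subset F\subset L$; then $\wt F=L$. Given a layer, we write
$$\Delta=\Gal(F/K),\qquad \nu=\sum_{g\in\Delta}g\in\Fp[\Delta],$$
and we let $j:V_K\to V_F$ be the natural map. On $V_F$ we have $\nu=j\circ N_{F/K}$. The point of the first lemma is that its bound does not depend on $F$.

\begin{lemma}\label{lem:norms}
For every layer $F$ we have $\dim\nu V_F\geq u(K)-r-d-t$.
\end{lemma}
\begin{proof}
Let $Y\subset V_K^\vee$ be the annihilator of $N_{F/K}V_F$. By Lemma \ref{lem:cheb} there are data $\eps_1,\dots,\eps_m$ of $K$, supported outside $T$, whose classes form a basis of $Y$. Each $\eps_i\circ N$ has class zero, so it is the datum of a character $\eta_i$ of $F$. This datum is $\Delta$-invariant. Hence $g\eta_i-\eta_i$ is unramified for $g\in\Delta$, and so it vanishes over $L$. In other words, $\eta_i|_L$ lies in the middle term of the exact sequence
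$$H^1(K,\Fp)\to H^1(L,\Fp)^\Gamma\to H^2(\Gamma).$$
For all $(c_i)$ in a subspace of $\Fp^m$ of dimension at least $m-r$, there is thus a character $\chi$ of $K$ with $\chi|_L=\sum c_i\eta_i|_L$. Then $\chi|_F-\sum c_i\eta_i$ is unramified. Outside $T$ the local norms of $F/K$ are surjective on the groups $U_v$, so the datum of $\chi$ agrees with $\sum c_i\eps_i$ outside $T$. By Lemma \ref{lem:cft}, $\sum c_i[\eps_i]$ is the class of a datum supported on $T$. As the primes of $T$ are prime to $p$, such data form a space of dimension at most $t$. Therefore $m-r\leq t$, which gives $\dim N_{F/K}V_F\geq u(K)-r-t$. Finally, $\ker j$ embeds in $H^1(\Delta,\mu_p(F))$, which has dimension at most $d$.
\end{proof}

\begin{lemma}\label{lem:choice}
Suppose that $u(K)\geq r+(n+1)d+t$. Let $F$ be a layer, and let $w\in V_K^\vee$ vanish on $\ker j$ and on $N_{F/K}V_F$. Then there are $z_1,\dots,z_n\in V_F^\vee$ with the following property. Let $\fQ_i$ be a prime given by Lemma \ref{lem:cheb} for $z_i$, and suppose that the primes $\fq_i$ of $K$ below the $\fQ_i$ are distinct and not in $T$. Then:
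\begin{enumerate}
\item each $\fq_i$ carries a non-zero datum $\eps_i$ of $K$ of class $w$;
\item the characters of $F$ that are unramified outside the primes above $\fq_1,\dots,\fq_n$, taken modulo the unramified characters, form a space of dimension $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $W=V_F^\vee$. By Lemma \ref{lem:norms} and transposition, $\dim\nu W\geq nd$. Choose elements $e_{is}\in W$, for $1\leq i\leq n$ and $1\leq s\leq d$, such that the $\nu e_{is}$ are linearly independent. The socle of $\Fp[\Delta]$ is $\Fp\nu$, so the $e_{is}$ are a basis of a free submodule $P$. As $\Fp[\Delta]$ is self-injective, we can write $W=P\oplus W'$.

Since $w$ vanishes on $\ker j$, there is a $z_0\in W$ with $z_0\circ j=w$. Then $\nu z_0=w\circ N_{F/K}=0$. So the component of $z_0$ in $P$ lies in $IP$, where $I$ is the augmentation ideal. Elements of $IW$ vanish on $j(V_K)$, and we may therefore assume that $z_0\in W'$. Let $g_1,\dots,g_d$ generate $\Delta$, and put
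$$z_i=z_0+\sum_{s=1}^d(g_s-1)e_{is}.$$
Then $z_i\circ j=w$ and $\nu z_i=0$. If $\sum\lambda_iz_i=0$ with $\lambda_i\in\Fp[\Delta]$, then projection to $P$ gives $\lambda_i(g_s-1)=0$ for all $i$ and $s$, so $\lambda_i\in\Fp\nu$. Hence the kernel of
\begin{equation}\label{eq:classmap}
\Fp[\Delta]^n\to W,\qquad(\lambda_i)\mapsto\sum\lambda_iz_i,
\end{equation}
has dimension $n$.

The prime $\fq_i$ splits completely in $F$. The datum at $\fQ_i$ can therefore be read as a datum $\eps_i$ at $\fq_i$, and its class is $z_i\circ j=w$. This proves (1). The data of $F$ supported above $\fq_1,\dots,\fq_n$ form a free $\Fp[\Delta]$-module on the given data at $\fQ_1,\dots,\fQ_n$, and the map taking a datum to its class is \eqref{eq:classmap}. So (2) follows from Lemma \ref{lem:cft}.
\end{proof}

Let $V(L/K)\subset V_K$ consist of the classes which become $p$-th powers in $L$. It contains $\ker j$ for every layer. The next lemma will let us assume that $w$ vanishes on it.

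\begin{lemma}\label{lem:kill}
Let $K'/K$ be cyclic of degree $p$ with $K'\not\subset L$. Then $N_{K'/K}:V_{K'}\to V_K$ is zero on $V(LK'/K')$.
\end{lemma}
\begin{proof}
If $\mu_p\not\subset K$, then $\mu_p\not\subset LK'$, and so $V(LK'/K')=0$. Suppose that $\mu_p\subset K$. Every character of $\Gal(LK'/K')\cong\Gamma$ comes from $K$. By Kummer theory, each class in $V(LK'/K')$ is then represented by some $a\in K^*$, whose norm is $a^p$.
\end{proof}

\begin{remark}
Suppose that $K$ is totally imaginary and contains $\mu_p$. Artin--Verdier duality \cite{Mazur} identifies $V_K^\vee$ with $H^2(\Spec\mathcal O_K,\Fp)$, and $V(\wt K/K)$ is $H^1(G_K,\mu_p)$. The values of $w$ on this subspace are then cup products in degree $3$. They obstruct the representation of $w$ by a prime that splits in a deep layer, and Lemma \ref{lem:kill} says that one base change of degree $p$ removes them.
\end{remark}

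\begin{lemma}\label{lem:step}
Suppose that $L/K$ has enough units. Let $\eps$ be a datum supported on $T$, possibly zero, whose class vanishes on $V(L/K)$. Then there is a finite prime $\fq\notin T$ not above $p$, a non-zero datum $\eps_1$ at $\fq$, and a character with datum $\eps+\eps_1$, such that the field $K'$ cut out by this character has the following properties: $K'\cap L=K$, and $LK'/K'$ is a tame tower with enough units which is unramified above $\fq$.
\end{lemma}
\begin{proof}
Choose a layer $F$ such that $\Delta$ is a deep quotient of $\Gamma$. At each $v\in T$ the ramification index of $F/K$ is divisible by $p$, and $v\nmid p$. So the local norms of units lie in $U_v^p$, and $\eps\circ N=0$. Thus Lemma \ref{lem:choice} applies with $n=1$ and $w=-[\eps]$. It gives a prime $\fq$ and a datum $\eps_1$ with $[\eps+\eps_1]=0$. Let $\chi$ be a character with datum $\eps+\eps_1$, and let $K'$ be the corresponding field. As $K'$ is ramified at $\fq$ and $L$ is not, we have $\Gal(LK'/K)=\Gamma\times C$. The extension $LK'/K'$ is unramified outside the primes above $T$, and $LK'\subset\wt{K_1K'}$.

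Suppose that this inclusion is strict. By Lemmas \ref{lem:deep} and \ref{lem:detect} there is an unramified extension $M/FK'$ of degree $p$, Galois over $K$, with $M\not\subset LK'$. The datum of $\chi|_F$ is $\eps_1\circ N$, so $M/F$ is ramified exactly above $\fq$. The group $\Gal(M/F)$ has order $p^2$. It has two distinct subgroups of order $p$, namely $\Gal(M/FK')$ and an inertia group, so it is elementary abelian. By Lemma \ref{lem:choice}(2), each of its characters is a multiple of $\chi|_F$ plus an unramified character. Therefore $M\subset\wt FK'=LK'$, a contradiction.

So $LK'=\wt{K_1K'}$, and $LK'/K'$ is a tame tower with group $\Gamma$. It has at most $pt$ ramified primes, while $u(K')\geq p\,u(K)$ by \eqref{eq:units}. Hence it has enough units.
\end{proof}

We can now prove the two propositions of Section \ref{sec:torsion}.

\begin{proof}[Proof of Proposition \ref{prop:ram}]
Each $v\in T$ is tamely ramified in a $p$-extension, so $U_v\neq U_v^p$. Choose a datum $\eps$ whose support is exactly $T$. First apply Lemma \ref{lem:step} to the zero datum, and call the resulting field $K^\circ$. It is unramified at $T$. So the ramified primes of $LK^\circ/K^\circ$ are those above $T$, with unchanged indices, and they form the support of $\eps\circ N$. By Lemma \ref{lem:kill}, the class of $\eps\circ N$ vanishes on $V(LK^\circ/K^\circ)$. Apply Lemma \ref{lem:step} to this datum to obtain $K'/K^\circ$.

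Consider a prime of $K^\circ$ above $T$, of ramification index $e$ in $LK^\circ$. Its inertia group in $\Gal(LK'/K^\circ)=\Gamma\times C$ is cyclic, hence of order $e$, and it maps onto $C$. So it meets $\Gal(LK'/K')$ in a group of order $e/p$. No other prime ramifies in $LK'/K'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ext}]
Here $L=\wt K$, $K_1=K$ and $T=\emptyset$. Let $\alpha\in H^2(G_K)$ be the class of $E$, and let $Z\cong\Fp$ be the kernel of $E\to G_K$. We first replace $K$ by the field which Lemma \ref{lem:step} attaches to the zero datum. This does not change $G_K$ and increases $u(K)$. By Lemmas \ref{lem:obs}(3) and \ref{lem:kill}, we may then assume that $w=o_K(\alpha)$ vanishes on $V(L/K)$.

Choose an open normal subgroup $U$ of $E$ such that $U\cap Z=1$ and $E/U$ is deep. Let $F$ be the layer fixed by the image of $U$ in $G_K$. The extension $E$ splits over $G_F=UZ/Z$, so $w$ vanishes on $N_{F/K}V_F$ by Lemma \ref{lem:obs}. We may therefore take $z_1,z_2$ as in Lemma \ref{lem:choice}.

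Choose $\fQ_1$ for $z_1$, with $\fq_1$ and $\eps_1$ as in that lemma. By Lemma \ref{lem:obs}(1) there is a solution $\rho$ with datum $\eps_1$. It is surjective, because inertia at $\fq_1$ maps onto $Z$. It cuts out a field $L_1\supset L$, ramified over $K$ exactly at $\fq_1$, with $\Gal(L_1/K)\cong E$. Let $F_1\subset L_1$ be the fixed field of $U$. Then $F_1/F$ has group $Z$ and is ramified above $\fq_1$. By Lemma \ref{lem:cheb} we can choose $\fQ_2$ for $z_2$ so that it is inert in $F_1$ and $\fq_2\neq\fq_1$.

Since $[\eps_1]=[\eps_2]=w$, there is a character of $K$ with datum $\eps_1-\eps_2$. Let $K'$ be the corresponding field. It is ramified at $\fq_2$, so $\Gal(L_1K'/K)=E\times C$. The inertia groups at $\fq_1$ and $\fq_2$ are cyclic subgroups of $Z\times C$ which map onto $C$. They have order $p$ and meet $E\times1$ trivially. Hence $L_1K'\subset\wt{K'}$, and it remains to prove equality.

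Suppose that the inclusion is strict. By Lemmas \ref{lem:deep} and \ref{lem:detect} there is an unramified extension $M/F_1K'$ of degree $p$, Galois over $K$, with $M\not\subset L_1K'$. The group $R=\Gal(M/F)$ is a central extension
$$1\to\Fp\to R\to Z\times C\to1,$$
and its inertia groups above $\fq_1$ and $\fq_2$ have order $p$. Let $R_2\subset R$ be a decomposition group at $\fQ_2$. Its inertia subgroup is normal of order $p$, hence central in $R_2$, and the quotient is cyclic. So $R_2$ is abelian. Moreover $R_2$ maps onto $Z\times C$, because $\fQ_2$ is inert in $F_1$ and ramified in $FK'$. It follows that $R$ is abelian. The inertia groups at $\fQ_1$ and $\fQ_2$ have distinct images in $Z\times C$, so together with the central $\Fp$ they generate $R$. Thus $R$ is elementary abelian.

The characters of $R$ are unramified outside the primes above $\fq_1$ and $\fq_2$. The extension $F_1/F$ is ramified above $\fq_1$ only, while $FK'/F$ is ramified above $\fq_2$. Their characters are therefore independent modulo unramified characters, and by Lemma \ref{lem:choice}(2) they span the space described there. Hence $M\subset\wt FF_1K'=L_1K'$, a contradiction. We conclude that $\wt{K'}=L_1K'$, so that $G_{K'}\cong E$ compatibly with the maps to $G_K$.
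\end{proof}

\end{document}
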